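\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{conv}[theo]{Convention}
\newtheorem{setup}[theo]{Setup}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\wt}{\widetilde}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\Nilp}{\mathrm{Nilp}}
\newcommand{\pH}{{}^pH}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\Irr}{Irr}
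\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Comp}{Comp}

\title{Geometric endoscopy and the components of Hitchin fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the irreducible summands of cuspidal Hecke eigensheaves by means of non-abelian Hodge theory, for any semisimple group and any complex curve of genus at least two. When the Higgs field of the eigenvalue is generically regular semisimple, we show that the summands partition the irreducible components of a Hitchin fibre, as predicted by Frenkel--Witten. We deduce an endoscopic formula for their characteristic cycles, valid for all irreducible eigenvalues.
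\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove a prediction of Frenkel--Witten \cite{FW} on the internal structure of $L$-packets in the geometric Langlands correspondence, and use it to compute characteristic cycles. Let $X$ be a smooth connected projective complex curve of genus $g\geq 2$, and let $G$ be a connected semisimple group with dual group $\check G$. Let $\sigma$ be a $\check G$-local system on $X$ which is irreducible, meaning that it has no reduction to a proper parabolic subgroup. Its automorphism group $S_\sigma$ is finite. The geometric Langlands equivalence \cite{GR1,GLC} provides a Hecke eigensheaf $\F_\sigma$ on $\Bun_G$ with eigenvalue $\sigma$, and a decomposition
\[
\F_\sigma\cong\bigoplus_{\rho\in\Irr(S_\sigma)}\F_{\sigma,\rho}^{\oplus\dim\rho}
\]
into irreducible perverse sheaves. The $\F_{\sigma,\rho}$ are the \emph{fractional Hecke eigensheaves} of \cite{FW}. They form the $L$-packet of $\sigma$.

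Frenkel--Witten were led to these sheaves by the geometry of the Hitchin map $h:M=T^\ast\Bun_G\to\A$. The groups $G$ and $\check G$ have the same Hitchin base $\A$, so the Higgs bundle $(\check E,\theta)$ corresponding to $\sigma$ defines a point $a=a(\sigma)\in\A$. Mirror symmetry \cite{KW} suggests that $\F_\sigma$ comes from a brane supported on the fibre $M_a=h^{-1}(a)$. When $S_\sigma$ is bigger than the centre of $\check G$, this fibre has extra irreducible components; this is the geometry behind Ng\^o's treatment of endoscopy \cite{Ng}. The prediction of \cite{FW}, analysed there in detail for $\mathrm{SL}_2$, is that the decomposition of $\F_\sigma$ mirrors the decomposition of $M_a$.

The prediction is phrased in the language of branes. To turn it into a mathematical statement we use non-abelian Hodge theory as the dictionary between sheaves and branes, following a proposal of Donagi--Pantev \cite{DP1}. The work of Sabbah \cite{Sa} and Mochizuki \cite{Mo1} attaches to a semisimple perverse sheaf $\F$ a Higgs sheaf, that is, a coherent sheaf on the cotangent bundle. We call its cycle $\Sigma(\F)$ the \emph{spectral cycle} of $\F$. It is usually not conic, and its limit $\spe\Sigma(\F)$ under scaling is the characteristic cycle $\CC(\F)$. Write $\A^\heartsuit\subseteq\A$ for the locus of characteristics which are regular semisimple at the generic point of $X$, and $\Comp(M_a)$ for the set of irreducible components of $M_a$. The prediction then reads as follows.

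\begin{conj}[Frenkel--Witten]\label{conjecture}
Let $\sigma$ be irreducible, and assume that $a=a(\sigma)$ lies in $\A^\heartsuit$.
\begin{enumerate}
\item Each $\Sigma(\F_{\sigma,\rho})$ is a sum of distinct irreducible components of $M_a$, and each component occurs for exactly one $\rho$.
\item If $G=\mathrm{SL}_2$ and $\sigma$ has monodromy in $\mathrm{O}_2\subseteq\mathrm{PGL}_2$, then this matches the two summands of $\F_\sigma$ with the two irreducible components of $M_a$.
\end{enumerate}
\end{conj}

Our main result proves this and says which component goes where. Let $\Lambda=X_\ast(T)=X^\ast(\check T)$ be the coweight lattice of $G$. If we order the eigenvalues of $a$ over a small disc in $X$, then each $\lambda\in\Lambda$ defines a modification of Higgs bundles, and hence a permutation $\tau_\lambda$ of $\Comp(M_a)$. The resulting action of $\Lambda$ is transitive. The same ordering diagonalizes $\theta$, and so embeds $S_\sigma$ in $\check T$. Let $Y_{\Kos}$ be the component of $M_a$ which meets the Kostant section.

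\begin{theo}\label{main intro}
Let $\sigma$ be irreducible, with $a=a(\sigma)\in\A^\heartsuit$. Then $\tau_\lambda Y_{\Kos}\mapsto\lambda|_{S_\sigma}$ is a well-defined surjection $\inv:\Comp(M_a)\to\Irr(S_\sigma)$, and
\[
\Sigma(\F_{\sigma,\rho})=\sum_{\inv(Y)=\rho}[Y]
\]
for every $\rho\in\Irr(S_\sigma)$. Moreover, Conjecture \ref{conjecture} holds.
\end{theo}

The full statement is Theorem \ref{main}, which also gives a condition for $\inv$ to be bijective. For an arbitrary irreducible $\sigma$ we show that the spectral cycles are still supported on $M_{a(\sigma)}$ (Proposition \ref{support}). The closest earlier results that we know of are due to Donagi--Pantev \cite{DP3} and Donagi--Pantev--Simpson \cite{DPS}. They construct eigensheaves from smooth Hitchin fibres in rank two, for the projective line with five marked points and for curves of genus two, respectively. We are not aware of earlier results of this kind for singular fibres, where the endoscopic phenomena occur.

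\medskip

Sections \ref{sec: spectral} and \ref{sec: eigensheaves} contain the proof. We go in the opposite direction to \cite{DP3,DPS}: we start from the eigensheaves and read off their Higgs sheaves from the Hecke property. On the one hand, the spectral action splits a Hecke operator at $\sigma$ according to the representations of $S_\sigma$. On the other hand, if the point of modification is allowed to move, then the spectral cycle of a Hecke transform lives on $M\times T^\ast X$, and the second coordinate separates an extreme weight from all the other weights. Comparing the two descriptions along the sheet of an extreme weight determines the multiplicities. Only transverse intersections are involved, so the singularities of the Schubert varieties play no role.

\medskip

In Section \ref{sec: consequences} we pass to characteristic cycles, where a deformation argument removes the assumption on $a(\sigma)$. An element $s\in S_\sigma$ determines an endoscopic datum, with its own Hitchin base $\A_{\mf e}\to\A$. Over a general point of $\A_{\mf e}$, it also determines a function $\kappa(\tau_\lambda Y_{\Kos})=\lambda(s)$ on the components of the Hitchin fibre. We obtain the following analogue of the endoscopic character identities.

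\begin{theo}\label{intro cc}
Let $\sigma$ be any irreducible $\check G$-local system and let $s\in S_\sigma$. If $a\in\A$ is the image of a general point of $\A_{\mf e}$, then
\[
\sum_{\rho\in\Irr(S_\sigma)}\tr\rho(s)\cdot\CC(\F_{\sigma,\rho})=\spe\Big(\sum_{Y\in\Comp(M_a)}\kappa(Y)\,[Y]\Big).
\]
\end{theo}

This determines the characteristic cycle of every $\F_{\sigma,\rho}$, and expresses its generic rank as a weighted count of Higgs fields. For $s=1$ it says that $\CC(\F_\sigma)$ is the cycle of the global nilpotent cone. That identity is due to Beilinson--Drinfeld for opers \cite{BD} and to Gaitsgory--Raskin for groups with connected centre \cite[Thm.~6.1.3]{GR1}, who expected it to hold in general. The recent preprint \cite{SLn} treats it for central quotients of $\mathrm{SL}_n$. These results concern the whole of $\F_\sigma$, rather than its summands.

\section{Spectral cycles and Hecke operators}\label{sec: spectral}

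This section describes the effect of a Hecke operator on spectral cycles. No eigensheaves appear yet. Perverse sheaves have complex coefficients and are algebraically constructible. Coherent sheaves and cycles on a cotangent bundle $T^\ast Y$ may be analytic along $Y$, but are algebraic along the fibres. For such a cycle $Z$, we write $\spe Z=\lim_{t\to0}tZ$ for its specialization under scaling. A smooth morphism $f:Y'\to Y$ gives maps
\[
T^\ast Y'\xleftarrow{\ i_f\ }Y'\times_YT^\ast Y\xrightarrow{\ \pi_f\ }T^\ast Y,
\]
where $i_f$ is the inclusion of the covectors which vanish along the fibres of $f$. We first record what we need from non-abelian Hodge theory.

\begin{theo}[Sabbah, Mochizuki]\label{twistor}
For every smooth quasiprojective variety $Y$ there is an additive functor $\F\mapsto\Sp(\F)$, from semisimple perverse sheaves on $Y$ to coherent sheaves on $T^\ast Y$, with the following properties.
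\begin{enumerate}
\item If $f:Y'\to Y$ is smooth of relative dimension $n$, then canonically $\Sp(f^\ast\F[n])\cong i_{f\ast}\pi_f^\ast\Sp(\F)$.
\item If $L$ is a semisimple local system on $X$, then $\Sp(\F\boxtimes L[1])\cong\Sp(\F)\boxtimes\Sp_L$, where $\Sp_L$ is the Higgs bundle of $L$, viewed as a sheaf on $T^\ast X$.
\item If $f:Y'\to Y$ is smooth and projective and $\F'$ is a semisimple perverse sheaf on $Y'$, then each $\pH^j(f_\ast\F')$ is semisimple, and
\[
\Sp(\pH^j(f_\ast\F'))\cong H^j\big(R\pi_{f\ast}(\omega_f\otimes Li_f^\ast\Sp(\F'))\big).
\]
\item The support of $\Sp(\F)$ has dimension at most $\dim Y$. Its cycle $\Sigma(\F)$ in that dimension satisfies $\spe\Sigma(\F)=\CC(\F)$.
\end{enumerate}
\end{theo}

\begin{proof}
We explain how this is contained in \cite{Sa,Mo1}; see \cite[Ch.~14]{Mo2} for the formalism on algebraic varieties. By \cite{Mo1}, the regular holonomic $D$-module of $\F$ underlies a unique purely imaginary polarizable pure twistor $D$-module of a given weight which extends regularly to a compactification, and this is functorial in $\F$. In particular, it is the fibre at $\hbar=1$ of a holonomic module $\mc M$ over the algebra generated by functions and by $\hbar$ times vector fields, and $\mc M$ is flat over the $\hbar$-line. We let $\Sp(\F)$ be the fibre of $\mc M$ at $\hbar=0$.

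Smooth pullback, and tensor product with a harmonic bundle pulled back from $X$, preserve this class of twistor modules. Uniqueness then gives (1) and (2). By the direct image theorem \cite[Thm.~6.1.1]{Sa}, in the form given in \cite{Mo1}, the cohomology modules of the direct image under a projective map also belong to this class. They are therefore flat over the $\hbar$-line, so their formation commutes with restriction to $\hbar=0$. There the relative de Rham complex becomes the Koszul complex computing $\omega_f\otimes Li_f^\ast$, which gives (3).

For (4), holonomicity means that the characteristic variety of $\mc M$ lies in the product of a conic Lagrangian and the $\hbar$-line. By flatness, all fibres of $\mc M$ then have the same characteristic cycle (see \cite[\S1.2]{Sa}). At $\hbar=1$ it is $\CC(\F)$. At $\hbar=0$ it is the cycle of the graded module of $\Sp(\F)$ for a good filtration, which is $\spe\Sigma(\F)$.
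\end{proof}

By part (1), the construction descends to smooth stacks such as $\Bun_G$, and the other parts may be applied on charts.

\medskip

We now set up notation for Hecke operators. Fix a maximal torus and a Borel subgroup $T\subseteq B=TN$ of $G$, with Weyl group $W$. We use the Killing form to view Higgs fields as sections of $\ad(E)\otimes K$, where $K$ is the canonical bundle. Their eigenvalues lie in $\mf t\cong\mf t^\ast=\check{\mf t}$, and pair with $\Lambda$. For any $\lambda\in\Lambda$, dominant or not, let $V_\lambda$ be the irreducible representation of $\check G$ with extreme weight $\lambda$, and let $\Gr^\lambda$ be the $G[[z]]$-orbit of $z^\lambda$ in the affine Grassmannian.

Let $E$ be a $G$-bundle, trivialized on the formal disc at $x\in X$, and let $z$ be a coordinate there. An element $\gamma\in G((z))$ defines a modification $E^\gamma$ of $E$ at $x$. Let $\Hk^{\leq\lambda}$ be the stack of modifications with $\gamma$ in the closure of $\Gr^\lambda$. It has a map $q$ to $\Bun_G$, recording $E$, and a map $p$ to $\Bun_G\times X$, recording $(E^\gamma,x)$. The Hecke operator $T_{V_\lambda}$ pulls back along $q$, tensors with the intersection complex, and pushes forward along $p$. We normalize shifts so that the trivial representation sends $\F$ to $\F\boxtimes\C[1]$.

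\begin{conv}\label{signs}
The identification of $H^0(X,\ad(E)\otimes K)$ with $T_E^\ast\Bun_G$ involves a choice of sign. We choose it so that Lemma \ref{covectors}(1) holds as stated. The other choice replaces $M_a$ by its image under scaling by $-1$ throughout, and has no effect on characteristic cycles.
\end{conv}

Let $\wt\Hk{}^\lambda\to\Hk^{\leq\lambda}$ be the resolution of singularities given by an algorithm which commutes with smooth morphisms \cite[Thm.~3.36]{Ko}. It is an isomorphism over the open stratum $\gamma\in\Gr^\lambda$. We keep the letters $p$ and $q$ for the maps out of $\wt\Hk{}^\lambda$. The stack $\Hk^{\leq\lambda}$ is locally a product over $(E,x)$, and also over $(E^\gamma,x)$. It follows that $q$ is now smooth, and that $p$ is smooth and projective. Moreover, $\wt\Hk{}^\lambda$ is the twisted product of $\Bun_G\times X$ with a resolution $\wt\Gr{}^\lambda$ of the Schubert variety, which is equivariant for the connected group $G[[z]]\rtimes\mathrm{Aut}(\C[[z]])$. By the decomposition theorem,
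\begin{equation}\label{resolution}
\wt T_\lambda\F:=p_\ast q^\ast\F[\dim\Gr^\lambda+1]\cong T_{V_\lambda}\F\oplus\bigoplus_\mu T_{V_\mu}\F\otimes C_\mu,
\end{equation}
where $\Gr^\mu$ runs through the smaller strata and the $C_\mu$ are finite-dimensional graded vector spaces. The weights of these $V_\mu$ are non-extreme weights of $V_\lambda$.

The next computation goes back to Nadler--Yun \cite{NY}. Near $x$ we write a Higgs field on $E$ as $\varphi=\phi\,dz$, with $\phi\in\mf g[[z]]$.

\begin{lemm}\label{covectors}
Let $y\in\wt\Hk{}^\lambda$ lie over $(E,E^\gamma,x)$. Let $\varphi$ and $\varphi'$ be Higgs fields on $E$ and $E^\gamma$, and let $\xi\in T_x^\ast X$.
\begin{enumerate}
\item If $q^\ast\varphi=p^\ast(\varphi',\xi)$ at $y$, then $\varphi=\varphi'$ away from $x$, and
\[
\xi=\Res_{z=0}\langle\varphi,(\partial_z\gamma)\gamma^{-1}\rangle\,dz.
\]
\item If $\gamma\in\Gr^\lambda$, then the cotangent space at $y$ to the fibre of $p$ is isomorphic to $T_\gamma\Gr^\lambda$, in such a way that the restriction of $q^\ast\varphi$ becomes the value at $\gamma$ of the vector field defined by $\phi$.
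\end{enumerate}
\end{lemm}

\begin{proof}
Any first order deformation of $E$, $x$, the trivialization and the coordinate gives a tangent vector at $y$, by keeping the point of $\wt\Gr{}^\lambda$ fixed. We test the equality in (1) on two kinds of such vectors. First, reglue $E$ at a point $x_1\neq x$ using a Laurent section $\eta$ of $\ad(E)$. This reglues $E^\gamma$ in the same way, so $\Res_{x_1}\langle\varphi-\varphi',\eta\rangle=0$ for all $\eta$, and hence $\varphi=\varphi'$. Second, keep $E$ and its trivialization, and move $x$ by translating $z$. This replaces $\gamma(z)$ by $\gamma(z-\epsilon)$, so it reglues $E^\gamma$ using $-(\partial_z\gamma)\gamma^{-1}$. Since $q^\ast\varphi$ vanishes on this vector, we get the formula for $\xi$.

For (2), put $L=\mf g[[z]]$ and $L'=\Ad_\gamma L$. The tangent space to the fibre of $p$ is $L'/(L\cap L')$, and up to sign $q^\ast\varphi$ is the functional $\Res\langle\varphi,-\rangle$ on it. Both $L$ and $L'$ are their own orthogonal complements for the residue pairing. The dual of $L'/(L\cap L')$ is therefore $L/(L\cap L')=T_\gamma\Gr^\lambda$, and our functional corresponds to the class of $\phi$.
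\end{proof}

Before applying this, we define the operators $\tau_\lambda$, which are the abelianized Hecke operators of \cite{DP2}. Let $a\in\A^\heartsuit$. Choose a small disc $D\subseteq X$ with coordinate $z$, over which $a$ is regular semisimple, and a holomorphic map $u:D\to\mf t$ such that $u\,dz$ lifts $a$. Over $D$, every $(E,\varphi)\in M_a$ has a unique reduction to $T$ in which $\varphi=u\,dz$. Modifying this $T$-bundle by $\lambda$ at $x\in D$ defines an automorphism $\tau_{\lambda,x}$ of $M_a$. It varies continuously with $x$, so the induced permutation $\tau_\lambda$ of $\Comp(M_a)$ is independent of $x$. We write $\Gamma_\lambda\subseteq T^\ast D$ for the graph of $\langle\lambda,u\rangle\,dz$.

\begin{prop}\label{hecke}
Let $\F$ be a semisimple perverse sheaf on $\Bun_G$, and let $Z_\lambda\subseteq M\times T^\ast X$ be the union of the supports of the sheaves $\Sp(\pH^j\wt T_\lambda\F)$.
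\begin{enumerate}
\item Let $(E',\varphi',x,\xi)\in Z_\lambda$, and let $u_0\in\mf t$ be such that $u_0\,dz$ lifts $h(\varphi')(x)$. If $x$ avoids a finite set depending only on $\varphi'$, then $\xi=\langle\nu,u_0\rangle\,dz$ for some weight $\nu$ of $V_\lambda$.
\item Let $(E,\varphi)$ lie in the support of $\Sp(\F)$, let $x\in X$, and let $u_0\,dz$ lift $h(\varphi)(x)$. If $\lambda$ is fixed by the stabilizer of $u_0$ in $W$, then $(x,\langle\lambda,u_0\rangle\,dz)$ lies in the image of $Z_\lambda$ in $T^\ast X$.
\item Assume that $\Sp(\F)$ is set-theoretically supported on $M_a$, where $a\in\A^\heartsuit$. Choose $D$ and $u$ as above, and assume that $\Gamma_\lambda$ is disjoint from $\Gamma_\nu$ for all weights $\nu\neq\lambda$ of $V_\lambda$. Then, for every $Y\in\Comp(M_a)$, the multiplicity of $\tau_\lambda Y\times\Gamma_\lambda$ in the restriction of $\Sigma(\pH^0\wt T_\lambda\F)$ to $M\times T^\ast D$ is equal to the multiplicity of $Y$ in $\Sigma(\F)$.
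\end{enumerate}
\end{prop}

\begin{proof}
On $\wt\Hk{}^\lambda\times_{q}M$, restricting $q^\ast\varphi$ to the fibres of $p$ gives a section $\mathsf v$ of the relative cotangent bundle of $p$. Let $\mc N$ be the Koszul complex of $\mathsf v$, tensored with the pullback of $\Sp(\F)$. By Theorem \ref{twistor}(1) and (3), the $\Sp(\pH^j\wt T_\lambda\F)$ are the cohomology sheaves of the direct image of $\mc N$ under the proper map $\pi_p$. By Nakayama's lemma, the support of $\mc N$ consists of the zeros $(y,\varphi)$ of $\mathsf v$ for which $(E,\varphi)$ is in the support of $\Sp(\F)$. The image of such a point is described by Lemma \ref{covectors}(1).

\medskip

We start with (1). The Higgs field $\varphi'$ lies in a Borel subalgebra over some finite extension of $\C(X)$, and we exclude the points where this extension ramifies. Our point is the image of some $(y,\varphi)$ in the support of $\mc N$. As $\varphi=\varphi'$ away from $x$ and the flag variety is proper, we may trivialize $E$ at $x$ so that $\phi\in\mf b[[z]]$. By the Iwasawa decomposition we may take $\gamma=nz^\nu$ with $n\in N((z))$, and then $\nu$ is a weight of $V_\lambda$ by \cite[\S3]{MV}. Now $(\partial_z\gamma)\gamma^{-1}\in z^{-1}\nu+\mf n((z))$. So $\xi/dz$ is the pairing of $\nu$ with the image of $\phi(0)$ in $\mf t$, and this image is $W$-conjugate to $u_0$.

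\medskip

For (2) we use the choice of modification from \cite[\S20]{AGKRRV}. Let $\mf m\subseteq\mf g$ be the centralizer of $u_0$. Trivialize $E$ so that the semisimple part of $\phi(0)$ is $u_0$. Then $\ad\phi(0)$ is invertible on $\mf g/\mf m$, so by Hensel's lemma we may arrange that $\phi\in\mf m[[z]]$. Let $y$ be given by $\gamma=z^\lambda$. By assumption $\lambda$ centralizes $\mf m$, so $\gamma$ is a zero of the vector field of $\phi$. By Lemma \ref{covectors}, the point $(y,\varphi)$ lies in the support of $\mc N$ and maps to $(E^\gamma,\varphi,x,\langle\lambda,u_0\rangle\,dz)$.

The derivative of the vector field at $\gamma$ is the action of $\ad\phi$ on $L/(L\cap L')$. This space is a finite-dimensional quotient of $(\mf g/\mf m)[[z]]$, on which $\ad\phi$ is invertible. Hence the zero is nondegenerate. The same argument applies with $E$ and $E^\gamma$ exchanged, and shows that $y$ is isolated among the points of its $p$-fibre at which $\varphi$ remains regular. In other words, $(y,\varphi)$ is isolated in its fibre under $\pi_p$ restricted to the support of $\mc N$. Over a small neighbourhood of the image point, $\mc N$ therefore has a direct summand which is nonzero at $(y,\varphi)$ and whose support is finite over the base. The direct image of this summand is nonzero at the image point, which proves (2).

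\medskip

Finally we prove (3). Let $(y,\varphi)$ be a point of the support of $\mc N$ lying over $x\in D$, and trivialize $E$ so that $\varphi=u\,dz$. Since $u(x)$ is regular, the only modifications at $x$ on which $\varphi$ remains regular are those given by elements $\nu\in\Lambda$. Here $\nu$ must be a weight of $V_\lambda$, and $(y,\varphi)$ maps to $M_a\times\Gamma_\nu$. By the disjointness assumption, only the open and closed part of the support where $\nu=\lambda$ contributes near $M\times\Gamma_\lambda$.

This part lies in the open stratum and consists of nondegenerate zeros, by the computation above. Along it, the zero scheme of $\mathsf v$ is therefore \'etale over $M\times D$, and $\mc N$ is the pullback of $\Sp(\F)$ to this zero scheme, twisted by a line bundle and placed in degree $0$. On this part $\pi_p$ is the embedding
\[
((E,\varphi),x)\mapsto\big(\tau_{\lambda,x}(E,\varphi),\,x,\,\langle\lambda,u(x)\rangle\,dz\big),
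\]
and the equality of multiplicities follows.
\end{proof}

\section{Eigensheaves and Hitchin fibres}\label{sec: eigensheaves}

We now specialize to eigensheaves, beginning with the facts that we use about the Hitchin map and the geometric Langlands equivalence. The map $h$ is flat, with fibres of pure dimension $d=(g-1)\dim G$ \cite{BD,Gi}. Fix a square root of $K$. It determines the Kostant section of $h$, which is compatible with scaling and along which $h$ is smooth. In particular, every fibre $M_a$ has a unique component $Y_{\Kos}$ meeting this section. We refer to that of the nilpotent cone $M_0$ as the \emph{Kostant component}.

Let $\LS$ be the stack of Betti $\check G$-local systems. Its irreducible locus is a smooth Deligne--Mumford stack. For irreducible $\sigma$, write $i_\sigma:[\ast/S_\sigma]\to\LS$ for the inclusion of the residual gerbe.

\begin{theo}[\cite{GR1,GLC}]\label{glc}
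There is an equivalence
\[
\mathbb L:\mathrm{Shv}_{\Nilp}(\Bun_G)\to\mathrm{IndCoh}_{\Nilp}(\LS),
\]
defined on the category of all Betti sheaves with nilpotent singular support, with the following properties. Put $\F_{\sigma,\rho}=\mathbb L^{-1}(i_{\sigma\ast}\rho)$ for $\sigma$ irreducible and $\rho$ a representation of $S_\sigma$.
\begin{enumerate}
\item The functor $T_V[-1]$ corresponds to tensor product with the universal local system on $\LS\times X$ attached to $V$.
\item If $\rho$ is irreducible, then $\F_{\sigma,\rho}$ is an irreducible perverse sheaf.
\item The multiplicity of the Kostant component in $\CC(\F_{\sigma,\rho})$ is $\dim\rho^{S_\sigma}$.
\end{enumerate}
\end{theo}

The Betti form of the equivalence is obtained in \cite{GR1}, and part (2) is in \cite[\S6]{GR1}\footnote{We use the square root of $K$ to remove the half-twist of \cite{GR1}. We also shift $\mathbb L$ so that (2) holds, and compose it with the Chevalley involution if this is needed to match our convention for $T_V$.}. For (3), the equivalence carries the Whittaker coefficient to the functor of global sections, and the Euler characteristic of the Whittaker coefficient is the multiplicity of the Kostant component by \cite{FR} (see also \cite{NT}). The eigensheaf $\F_\sigma$ is the one attached to the regular representation.

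Next we need the fractional Hecke property of \cite{FW}. We derive it by restricting the spectral action to the residual gerbe, as is done for global and local shtukas in \cite{LZ} and \cite{HJ}. For a representation $V$ of $\check G$, let $V_\sigma$ be the associated local system on $X$. It is semisimple and has an action of $S_\sigma$. Set $V_{\sigma,\delta}=\Hom_{S_\sigma}(\delta,V_\sigma)$.

\begin{lemm}\label{fractional}
We have $T_V\F_{\sigma,\rho}\cong\bigoplus_{\delta\in\Irr(S_\sigma)}\F_{\sigma,\delta\otimes\rho}\boxtimes V_{\sigma,\delta}[1]$. In particular, $T_V\F_\sigma\cong\F_\sigma\boxtimes V_\sigma[1]$.
\end{lemm}

\begin{proof}
The restriction of the universal local system to $[\ast/S_\sigma]\times X$ is $\bigoplus_\delta\delta\boxtimes V_{\sigma,\delta}$. Now use Theorem \ref{glc}(1) and the projection formula for $i_\sigma$.
\end{proof}

Let $(\check E,\theta)$ be the stable $\check G$-Higgs bundle corresponding to $\sigma$, and $a(\sigma)\in\A$ its characteristic. Simpson's correspondence is a tensor equivalence \cite{Si1}. Hence $S_\sigma$ is the automorphism group of $(\check E,\theta)$, and the Higgs bundle of $V_{\sigma,\delta}$ is $\Hom_{S_\sigma}(\delta,V_{\check E})$.

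\begin{prop}\label{support}
For every irreducible $\sigma$, the sheaf $\Sp(\F_\sigma)$ is set-theoretically supported on $M_{a(\sigma)}$.
\end{prop}

\begin{proof}
Let $(E,\varphi)$ be a point of the support, and let $x\in X$ avoid the finite set of Proposition \ref{hecke}(1). Choose $u,v\in\mf t$ such that $u\,dz$ and $v\,dz$ lift $h(\varphi)(x)$ and $a(\sigma)(x)$, respectively. It is enough to show that $u\in Wv$.

By (\ref{resolution}), Lemma \ref{fractional} and Theorem \ref{twistor}(2), the part of $Z_\lambda$ over $x$ is the product of the support of $\Sp(\F_\sigma)$ with the set of $\langle\nu,v\rangle\,dz$, for $\nu$ a weight of $V_\lambda$. The first two parts of Proposition \ref{hecke} therefore give the following.
\begin{itemize}
\item[(a)] For every $\lambda$, we have $\langle\lambda,v\rangle=\langle\nu,u\rangle$ for some weight $\nu$ of $V_\lambda$.
\item[(b)] For every $\lambda$ fixed by the stabilizer $W_u$ of $u$, we have $\langle\lambda,u\rangle=\langle\nu,v\rangle$ for some weight $\nu$ of $V_\lambda$.
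\end{itemize}
Let $\ell:\C\to\R$ be $\R$-linear. Identify $\Lambda\otimes\R$ with its dual by a $W$-invariant inner product, and let $u_\ell$ and $v_\ell$ be the vectors corresponding to $\ell\langle-,u\rangle$ and $\ell\langle-,v\rangle$. The weights of $V_\lambda$ lie in the convex hull of $W\lambda$, so (a) gives $(\lambda,v_\ell)\leq\max_w(w\lambda,u_\ell)$. By homogeneity and continuity this holds for all real $\lambda$. Taking $\lambda=v_\ell$, we get
\[
|v_\ell|^2\leq\max_{w\in W}(wv_\ell,u_\ell)\leq|v_\ell||u_\ell|.
\]
Similarly, (b) gives $(\lambda,u_\ell)\leq\max_w(w\lambda,v_\ell)$ for all real $\lambda$ fixed by $W_u$. The vector $u_\ell$ is one of these, so $|u_\ell|^2\leq|u_\ell||v_\ell|$. Thus $|u_\ell|=|v_\ell|$, the displayed inequalities are equalities, and $u_\ell=w_\ell v_\ell$ for some $w_\ell\in W$. As $W$ is finite, the same $w$ occurs for two linearly independent $\ell$, and then $u=wv$.
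\end{proof}

We also need to know that the $\tau_\lambda$ reach all components. This is due to Ng\^o.

\begin{lemm}\label{components}
Let $a\in\A^\heartsuit$. Then $M_a$ is generically reduced, and $\Lambda$ acts transitively on $\Comp(M_a)$.
\end{lemm}

\begin{proof}
Let $J_a$ be the regular centralizer group scheme on $X$, and $P_a$ the Picard stack of $J_a$-torsors, which is smooth of dimension $d$. The everywhere regular Higgs bundles form an open substack of $M_a$ which is a torsor under $P_a$ \cite{DG}, \cite[\S4.3]{Ng}. Its complement has dimension less than $d$. Indeed, the product formula \cite[\S4.15--4.16]{Ng} reduces this to the fact that the irregular locus of an affine Springer fibre has smaller dimension than the whole fibre \cite[\S4]{KL}, \cite[\S3.10]{Ng}\footnote{Ng\^o works in positive characteristic, with a twisting line bundle of large degree. The local dimension estimate and the gluing argument behind the product formula use neither assumption.}. Since $M_a$ has pure dimension $d$, it is generically reduced and $\pi_0(P_a)$ acts transitively on its components.

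The generic fibre of $J_a$ is a torus over $\C(X)$, so it has no nontrivial torsors and satisfies weak approximation \cite{CG}. Hence any $J_a$-torsor can be trivialized away from finitely many points at which $a$ is regular semisimple. Its action on $M_a$ is then a composite of modifications by coweights at these points. Moving the points into $D$ along paths in the regular semisimple locus, we see that it acts on $\Comp(M_a)$ as some $\tau_\lambda$.
\end{proof}

Assume from now on that $a=a(\sigma)\in\A^\heartsuit$, and fix $D$ and $u$. Trivialize $\check E$ over $D$ so that $\theta=u\,dz$. An automorphism of $(\check E,\theta)$ is then given over $D$ by a map to $\check T$ of finite order, which must be constant. This identifies $S_\sigma$ with a subgroup of $\check T$, so that $\Irr(S_\sigma)$ is its group of characters. Let $W_a\subseteq W$ be the monodromy group of $u$ over the regular semisimple locus of $a$. Analytic continuation shows that $S_\sigma\subseteq\check T^{W_a}$, and that $\tau_{w\lambda}=\tau_\lambda$ for $w\in W_a$. We can now prove the main theorem.

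\begin{theo}\label{main}
Let $\sigma$ be irreducible, with $a=a(\sigma)\in\A^\heartsuit$. There is a unique map $\inv:\Comp(M_a)\to\Irr(S_\sigma)$ such that $\inv(\tau_\lambda Y_{\Kos})=\lambda|_{S_\sigma}$ for all $\lambda\in\Lambda$. It is surjective, and
\[
\Sigma(\F_{\sigma,\rho})=\sum_{\inv(Y)=\rho}[Y]
\]
for all $\rho\in\Irr(S_\sigma)$. If $S_\sigma=\check T^{W_a}$, then $\inv$ is bijective.
\end{theo}

\begin{proof}
By Proposition \ref{support}, we may write $\Sigma(\F_{\sigma,\rho})=\sum_Ym_\rho(Y)[Y]$, with $Y$ running through $\Comp(M_a)$. We first compute the coefficient of $Y_{\Kos}$. Consider the family of fibres $M_{t\cdot a}$ over the $t$-line. It is smooth along the Kostant section, so just one irreducible component of its total space passes through the Kostant point of $M_0$. This component contains the Kostant section, so it is the one swept out by $Y_{\Kos}$. Hence the Kostant component occurs in $\spe[Y]$ with multiplicity one if $Y=Y_{\Kos}$, and zero otherwise. Theorems \ref{twistor}(4) and \ref{glc}(3) now give
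\begin{equation}\label{kostant}
m_\rho(Y_{\Kos})=\begin{cases}1&\text{if $\rho$ is trivial,}\\0&\text{otherwise.}\end{cases}
\end{equation}

\medskip

Next, we claim that
\begin{equation}\label{translation}
m_{\lambda|_{S_\sigma}\otimes\rho}(\tau_\lambda Y)=m_\rho(Y)
\end{equation}
for all $\lambda$, $\rho$ and $Y$. After shrinking $D$, we may choose an $\R$-linear map $\ell:\C\to\R$ such that $\ell\langle\alpha,u\rangle$ is nowhere zero on $D$ for every root $\alpha$ of $\check G$. Call $\alpha$ positive if this function is positive. The $\lambda$ for which (\ref{translation}) holds form a subgroup of $\Lambda$, so we may assume that $\lambda$ is dominant. For any other weight $\nu$ of $V_\lambda$, the difference $\lambda-\nu$ is a nonzero sum of positive roots, and so $\Gamma_\lambda\cap\Gamma_\nu=\emptyset$. By Proposition \ref{hecke}(3), the right hand side of (\ref{translation}) is then the multiplicity of $\tau_\lambda Y\times\Gamma_\lambda$ in $\Sigma(\pH^0\wt T_\lambda\F_{\sigma,\rho})$.

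We compute this multiplicity a second time. For any $V$, our trivialization of $\check E$ over $D$ splits $V_{\check E}$ into weight spaces $V(\nu)$. On $V(\nu)$, the Higgs field is $\langle\nu,u\rangle\,dz$ and $S_\sigma$ acts by $\nu|_{S_\sigma}$. Lemma \ref{fractional} and Theorem \ref{twistor}(2) therefore show that, over $D$,
\[
\Sigma(T_V\F_{\sigma,\rho})=\sum_\nu\dim V(\nu)\cdot\Sigma(\F_{\sigma,\nu|_{S_\sigma}\otimes\rho})\times\Gamma_\nu.
\]
Apply this to the terms of (\ref{resolution}). The weight $\lambda$ occurs once in $V_\lambda$ and does not occur in any of the $V_\mu$. So the part lying over $\Gamma_\lambda$ is $\Sigma(\F_{\sigma,\lambda|_{S_\sigma}\otimes\rho})\times\Gamma_\lambda$, and the claim follows.

\medskip

By (\ref{kostant}) and (\ref{translation}), $m_\rho(\tau_\lambda Y_{\Kos})$ is one if $\rho=\lambda|_{S_\sigma}$, and zero otherwise. In particular, $\lambda|_{S_\sigma}$ depends only on the component $\tau_\lambda Y_{\Kos}$. Every component has this form by Lemma \ref{components}, so we obtain both the map $\inv$ and the formula. The map is surjective because every character of $S_\sigma$ extends to $\check T$. Finally, the transitive action of $\Lambda$ factors through the coinvariants $\Lambda_{W_a}=X^\ast(\check T^{W_a})$. If $S_\sigma=\check T^{W_a}$, then this group is $\Irr(S_\sigma)$, so $\inv$ is injective.
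\end{proof}

\begin{coro}
Conjecture \ref{conjecture} holds.
\end{coro}

\begin{proof}
Part (1) is immediate. In part (2), $S_\sigma$ contains the centre of $\mathrm O_2$, which has order two. The Higgs field $\theta$ is a nonzero anti-invariant one-form on the double cover of $X$ defined by $\pi_0(\mathrm O_2)$, and this cover is connected as $\sigma$ is irreducible. Hence $W_a=W$. Since $\check T^W$ has order two, it is equal to $S_\sigma$, and $\inv$ is bijective.
\end{proof}

\begin{rema}
We add two comments on Theorem \ref{main}.
\begin{enumerate}
\item The group $\check T^{W_a}$ may be infinite, and $M_a$ may have infinitely many components. The sums above are then locally finite on $M$. Note also that $S_\sigma$ can vary while $a$ stays fixed; the theorem describes how the components regroup when this happens.

\item The theorem says that $\Sp(\F_{\sigma,\rho})$ is generically a line bundle on each of its components. The conjectures of \cite{DP1} suggest that it should be given by a suitable Poincar\'e sheaf. We have only determined its cycle, and do not prove this finer statement.
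\end{enumerate}
\end{rema}

\section{Consequences for arbitrary packets}\label{sec: consequences}

We now drop the assumption that $a(\sigma)\in\A^\heartsuit$. It fails, for example, if $\sigma$ is unitary or if $S_\sigma$ is non-abelian. In the latter case it cannot be achieved by any deformation which preserves $S_\sigma$, so we deform with one automorphism at a time. The following notation is used for the rest of the paper.

\begin{setup}\label{setup}
Let $\sigma$ be an irreducible $\check G$-local system and let $s\in S_\sigma$.
\begin{itemize}
\item After conjugation, $s$ lies in $\check T$ and the monodromy of $\sigma$ lies in its centralizer $\check H\subseteq\check G$. Let $X'\to X$ be the resulting $\pi_0(\check H)$-torsor. We call $\mf e=(s,X')$ the endoscopic datum of $(\sigma,s)$.

\item Let $W_H$ be the Weyl group of $\check H^\circ$, and put $\mf c_H=\check{\mf t}/W_H$. This space has commuting actions of $\pi_0(\check H)$ and $\mathbb G_m$. Let $\A_{\mf e}$ be the space of sections of its twist by $X'$ and $K$. There is a natural map $\A_{\mf e}\to\A$.

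\item If $b\in\A_{\mf e}$ has image $a\in\A^\heartsuit$, we always choose the lift $u$ of $a$ over $D$ to be a lift of $b$, along some sheet of $X'$.
\end{itemize}
\end{setup}

\subsection{Characteristic cycles}

We need two lemmas. The first provides enough deformations, and the second shows that they do not change the quantity we want to compute.

\begin{lemm}\label{deformation}
Let $b\in\A_{\mf e}$ be general. Then the image of $b$ lies in $\A^\heartsuit$. Moreover, there is a continuous path of homomorphisms $\pi_1(X)\to\check H$, all irreducible in $\check G$, from $\sigma$ to one whose $\check H$-Higgs bundle has characteristic $b$.
\end{lemm}

\begin{proof}
By choosing generators of the invariant polynomials equivariantly, write $\mf c_H=\bigoplus_{e\geq1}R_e$, where $R_e$ is a representation of $\pi_0(\check H)$ of weight $e$. Here $R_1$ is the centre of $\check{\mf h}$, and $\bigoplus_{e\geq2}R_e$ is the adjoint quotient of $[\check{\mf h},\check{\mf h}]$. Twisting by $X'$ gives flat bundles $\mc R_e$ with finite monodromy, and $\A_{\mf e}=\bigoplus_eH^0(X,\mc R_e\otimes K^e)$. The local system $\mc R_1$ has no invariants, because $S_\sigma$ is finite. By Riemann--Roch,
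\[
\dim\A_{\mf e}=(g-1)\sum_e(2e-1)\dim R_e=(g-1)\dim\check H=:n.
\]

For the first assertion, it is enough to find one $b$ and one point of $X'$ at which $b$ is regular in $\check{\mf g}$. For $e\geq2$, the bundle $\mc R_e\otimes K^e$ is semistable of slope greater than $2g-1$, hence globally generated. The elements of $\check{\mf t}$ lifting values of sections at a point $x'\in X'$ therefore form a linear subspace which contains $\check{\mf t}\cap[\check{\mf h},\check{\mf h}]$. We must show that, for general $x'$, no root $\alpha$ of $\check G$ vanishes on this subspace. This is clear unless $\alpha$ vanishes on $\check{\mf t}\cap[\check{\mf h},\check{\mf h}]$, in which case it is a nonzero element of $R_1^\vee$. Let $X''$ be a connected component of $X'$. The sections of $\mc R_1\otimes K$ are the Galois-equivariant maps $R_1^\vee\to H^0(X'',K_{X''})$. Since $g\geq2$, Riemann--Roch shows that every irreducible representation of the Galois group occurs in the target. So one of these maps is nonzero on $\alpha$, as required.

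\medskip

For the second assertion we follow the usual proof that the Hitchin map is equidimensional. Let $\mc B$ be the stack of $\check H$-bundles inducing $X'$. It is smooth of dimension $n$, and $T^\ast\mc B$ is the stack of the corresponding Higgs bundles. Take a smooth connected chart $U\to\mc B$ through the bundle attached to $\sigma$, and put $Q=U\times_{\mc B}T^\ast\mc B\subseteq T^\ast U$. This is cut out by $\dim U-n$ equations, so its components have dimension at least $\dim U+n$.

The zero fibre of $Q\to\A_{\mf e}$ maps to the nilpotent cone of $\check G$, compatibly with the Liouville forms. That cone is conic and isotropic \cite{Gi}, so the zero fibre is isotropic in $T^\ast U$ and has dimension at most $\dim U$. By scaling and semicontinuity, the same bound holds for all fibres. Hence every component of $Q$ dominates $\A_{\mf e}$.

Choose a component through the Higgs bundle of $\sigma$. Its points which are stable as $\check G$-Higgs bundles form a dense open subset, which is path connected and maps onto a set containing a general $b$. Along a path in this subset the harmonic metric is unique, hence preserved by $s$, and varies continuously \cite{Si1,Si2}. Taking monodromy gives the required path.
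\end{proof}

\begin{lemm}\label{constancy}
The cycle $\sum_\rho\tr\rho(s)\CC(\F_{\sigma,\rho})$ is constant along any continuous path of homomorphisms $\sigma:\pi_1(X)\to\check H$ which are irreducible in $\check G$.
\end{lemm}

\begin{proof}
The characteristic cycle depends linearly on the function given by the Euler characteristics of the stalks \cite[\S9.7]{KS}. So it suffices to treat the stalks at a fixed bundle $E$. On a chart, the objects of $\mathrm{Shv}_{\Nilp}(\Bun_G)$ are weakly constructible for one fixed stratification, so their stalks at a point are their sections over one fixed small ball. The stalk functor at $E$ therefore commutes with limits as well as colimits, and is corepresented by a compact object. The image $\mc P_E$ of this object under $\mathbb L$ is a bounded coherent complex, and so it is perfect on the irreducible locus of $\LS$. By adjunction, the stalk of $\F_{\sigma,\rho}$ at $E$ is $\RHom_{S_\sigma}(i_\sigma^\ast\mc P_E,\rho)$. Hence
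\[
\sum_\rho\tr\rho(s)\,\chi\big((\F_{\sigma,\rho})_E\big)=\sum_j(-1)^j\tr\big(s\mid H^j(i_\sigma^\ast\mc P_E)\big).
\]
The right hand side is the trace of an endomorphism of a perfect complex, so it is continuous in $\sigma$. It takes values in a countable set, since $s$ has finite order. It is therefore constant along a path.
\end{proof}

We can now deduce Theorem \ref{intro cc}.

\begin{theo}\label{cc}
In Setup \ref{setup}, let $a\in\A$ be the image of a general point of $\A_{\mf e}$. Then $\kappa(\tau_\lambda Y_{\Kos})=\lambda(s)$ is a well-defined function on $\Comp(M_a)$, and
\[
\sum_{\rho\in\Irr(S_\sigma)}\tr\rho(s)\cdot\CC(\F_{\sigma,\rho})=\spe\Big(\sum_{Y\in\Comp(M_a)}\kappa(Y)\,[Y]\Big).
\]
This cycle is nonzero and depends only on $\mf e$.
\end{theo}

\begin{proof}
By Lemmas \ref{deformation} and \ref{constancy}, we may assume that the $\check H$-Higgs bundle of $\sigma$ has the given general point as its characteristic, so that $a(\sigma)=a\in\A^\heartsuit$. We may diagonalize $\theta$ over $D$ by a trivialization of this $\check H$-bundle. Since $s$ is central in $\check H$, the embedding $S_\sigma\subseteq\check T$ of \S\ref{sec: eigensheaves} then sends $s$ to itself. So $\kappa(Y)=\inv(Y)(s)$ is well defined, and Theorem \ref{main} gives
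\[
\sum_\rho\rho(s)\,\Sigma(\F_{\sigma,\rho})=\sum_Y\kappa(Y)\,[Y].
\]
The formula follows from Theorem \ref{twistor}(4). The Kostant component occurs with multiplicity one, so the cycle is nonzero. For two local systems with the same datum $\mf e$, we may choose a point of $\A_{\mf e}$ which is general for both, and this gives the last assertion.
\end{proof}

Write $N_{\mf e}$ for the cycle in Theorem \ref{cc}, and $\mf e(s)$ for the endoscopic datum of $(\sigma,s)$.

\begin{coro}\label{inversion}
For every irreducible $\sigma$ and every $\rho\in\Irr(S_\sigma)$, we have
\[
\CC(\F_{\sigma,\rho})=\frac1{|S_\sigma|}\sum_{s\in S_\sigma}\tr\rho(s^{-1})\,N_{\mf e(s)}.
\]
Moreover, $\CC(\F_\sigma)=N_{\mf e(1)}$ is the cycle $[M_0]$ of the scheme-theoretic nilpotent cone.
\end{coro}

\begin{proof}
The first formula follows from the orthogonality of characters. For $s=1$, the sum on the right in Theorem \ref{cc} is $[M_a]$ by Lemma \ref{components}, and $\spe[M_a]=[M_0]$ because $h$ is flat.
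\end{proof}

\subsection{Ranks}

On a dense open subset of each component of $\Bun_G$, the sheaf $\F_{\sigma,\rho}$ is a shifted local system, possibly zero. For a bundle $E$ in this subset we write $\rk_E\F_{\sigma,\rho}$ for its rank. Let $d_1,\dots,d_r$ be the degrees of $W$.

\begin{coro}\label{ranks}
Let $a$ and $\kappa$ be as in Theorem \ref{cc}, and let $E$ be a general point of a component of $\Bun_G$. Then $E$ has exactly $\prod_id_i^{(2d_i-1)(g-1)}$ Higgs fields $\varphi$ with $h(\varphi)=a$. Each of them lies on a unique component $Y_\varphi$ of $M_a$, and
\[
\sum_{\rho\in\Irr(S_\sigma)}\tr\rho(s)\cdot\rk_E\F_{\sigma,\rho}=\sum_\varphi\kappa(Y_\varphi).
\]
If $a(\sigma)\in\A^\heartsuit$, then $\rk_E\F_{\sigma,\rho}$ is the number of Higgs fields $\varphi$ on $E$ with $h(\varphi)=a(\sigma)$ and $\inv(Y_\varphi)=\rho$.
\end{coro}

\begin{proof}
Since $\dim M_0=d$, the bundles without nonzero nilpotent Higgs fields form a dense open substack $\mc U\subseteq\Bun_G$. For $E\in\mc U$, the space $T_E^\ast\Bun_G$ has dimension $d$. On it, $h$ is given by $(2d_i-1)(g-1)$ homogeneous polynomials of degree $d_i$ for each $i$, whose only common zero is the origin. Thus $M|_{\mc U}\to\mc U\times\A$ is finite and flat of the stated degree. The fibre $M_a$ is generically reduced, so for general $E$ its points above $E$ are reduced and each lies on just one component.

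By the same finiteness, the multiplicity of the zero section in $\spe[Y]$ is the degree of $Y$ over $\Bun_G$. The multiplicity of the zero section in a characteristic cycle is the generic rank. The two formulas now follow from Theorems \ref{cc} and \ref{main}.
\end{proof}

\begin{rema}
We end with two comments on these formulas.
\begin{enumerate}
\item For $s=1$, Corollary \ref{ranks} says that $\F_\sigma$ has generic rank $\prod_id_i^{(2d_i-1)(g-1)}$ on every component of $\Bun_G$. For non-central $s$ we do not have a closed form for the sum on the right in general. In particular, we make no claim that the ranks in a packet are proportional to $\dim\rho$.

\item The cycle $\sum_Y\kappa(Y)[Y]$ is an eigenvector for $\pi_0(P_a)$ in the top homology of $M_a$, so it belongs to one of the endoscopic pieces studied in \cite{Ng}. Theorem \ref{cc} thus matches Fourier analysis on $S_\sigma$ with Ng\^o's endoscopic decomposition, at the level of characteristic cycles.
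\end{enumerate}
\end{rema}

\begin{thebibliography}{99}

\bibitem{AGKRRV} D.~Arinkin, D.~Gaitsgory, D.~Kazhdan, S.~Raskin, N.~Rozenblyum and Y.~Varshavsky, \emph{The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.

\bibitem{BD} A.~Beilinson and V.~Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, manuscript.

\bibitem{CG} J.-L.~Colliot-Th\'el\`ene and P.~Gille, \emph{Remarques sur l'approximation faible sur un corps de fonctions d'une variable}, in: Arithmetic of higher-dimensional algebraic varieties, Progr. Math. 226, Birkh\"auser, 2004.

\bibitem{DG} R.~Donagi and D.~Gaitsgory, \emph{The gerbe of Higgs bundles}, Transform. Groups 7 (2002).

\bibitem{DP1} R.~Donagi and T.~Pantev, \emph{Geometric Langlands and non-abelian Hodge theory}, Surveys in Differential Geometry XIII, International Press, 2009.

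\bibitem{DP2} R.~Donagi and T.~Pantev, \emph{Langlands duality for Hitchin systems}, Invent. Math. 189 (2012).

\bibitem{DP3} R.~Donagi and T.~Pantev, \emph{Parabolic Hecke eigensheaves}, arXiv:1910.02357.

\bibitem{DPS} R.~Donagi, T.~Pantev and C.~Simpson, \emph{Twistor Hecke eigensheaves in genus 2}, arXiv:2403.17045.

\bibitem{FR} J.~F{\ae}rgeman and S.~Raskin, \emph{Non-vanishing of geometric Whittaker coefficients for reductive groups}, arXiv:2207.02955.

\bibitem{FW} E.~Frenkel and E.~Witten, \emph{Geometric endoscopy and mirror symmetry}, Commun. Number Theory Phys. 2 (2008).

\bibitem{GR1} D.~Gaitsgory and S.~Raskin, \emph{Proof of the geometric Langlands conjecture I: construction of the functor}, arXiv:2405.03599.

\bibitem{GLC} D.~Arinkin, D.~Beraldo, J.~Campbell, L.~Chen, J.~F{\ae}rgeman, D.~Gaitsgory, K.~Lin, S.~Raskin and N.~Rozenblyum (in various combinations), \emph{Proof of the geometric Langlands conjecture II--V}, preprints, 2024.

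\bibitem{Gi} V.~Ginzburg, \emph{The global nilpotent variety is Lagrangian}, Duke Math. J. 109 (2001).

\bibitem{HJ} D.~Hansen and C.~Johansson, \emph{A note on the cohomology of moduli spaces of local shtukas}, preprint, 2024.

\bibitem{KW} A.~Kapustin and E.~Witten, \emph{Electric-magnetic duality and the geometric Langlands program}, Commun. Number Theory Phys. 1 (2007).

\bibitem{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Grundlehren Math. Wiss. 292, Springer, 1990.

\bibitem{KL} D.~Kazhdan and G.~Lusztig, \emph{Fixed point varieties on affine flag manifolds}, Israel J. Math. 62 (1988).

\bibitem{Ko} J.~Koll\'ar, \emph{Lectures on resolution of singularities}, Ann. of Math. Stud. 166, Princeton University Press, 2007.

\bibitem{LZ} V.~Lafforgue and X.~Zhu, \emph{D\'ecomposition au-dessus des param\`etres de Langlands elliptiques}, preprint, 2018.

\bibitem{MV} I.~Mirkovi\'c and K.~Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007).

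\bibitem{Mo1} T.~Mochizuki, \emph{Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules I, II}, Mem. Amer. Math. Soc. 185 (2007).

\bibitem{Mo2} T.~Mochizuki, \emph{Mixed twistor $D$-modules}, Lecture Notes in Math. 2125, Springer, 2015.

\bibitem{NT} D.~Nadler and J.~Taylor, \emph{The Whittaker functional is a shifted microstalk}, preprint, 2022.

\bibitem{NY} D.~Nadler and Z.~Yun, \emph{Spectral action in Betti geometric Langlands}, Israel J. Math. 232 (2019).

\bibitem{Ng} B.~C.~Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. Inst. Hautes \'Etudes Sci. 111 (2010).

\bibitem{Sa} C.~Sabbah, \emph{Polarizable twistor $D$-modules}, Ast\'erisque 300 (2005).

\bibitem{Si1} C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. Inst. Hautes \'Etudes Sci. 75 (1992).

\bibitem{Si2} C.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. Inst. Hautes \'Etudes Sci. 80 (1994).

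\bibitem{SLn} \emph{A proof of the Gaitsgory--Raskin characteristic cycle identity in geometric Langlands for central quotients of $\mathrm{SL}_n$}, arXiv:2612.51055.

\end{thebibliography}

\end{document}
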